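\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\bbeta}{\boldsymbol{\beta}}
\newcommand{\bgamma}{\boldsymbol{\gamma}}
\newcommand{\NA}{\overline{\operatorname{NA}}}
\newcommand{\Exc}{\operatorname{Exc}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}

\begin{document}

\title[MMP for corank one foliations on K\"ahler varieties]{Minimal model program for corank one foliations on compact K\"ahler varieties}
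\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We establish the minimal model program for lc foliations of corank one on strongly $\Qq$-factorial klt compact K\"ahler varieties of any dimension. This consists of the transcendental base-point-free theorem, the cone and contraction theorems, the existence of flips, and the existence of good minimal models or Mori fiber spaces after adding a K\"ahler class. As an application, the minimal models of such a foliation on a compact K\"ahler manifold are connected by flops. No resolution of singularities of the foliation is used.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout, a variety is an irreducible normal compact complex analytic space.

\medskip

\noindent\textbf{Minimal models of foliations on algebraic varieties.} The minimal model program for a foliation $\Ff$ aims to make $K_\Ff$ nef by divisorial contractions and flips. In corank one, it was carried out on surfaces in \cite{McQ08,Bru15} and on threefolds in \cite{CS21,CM24}; see \cite{Adj26} for adjoint structures on threefolds. These results rest on the reduction of singularities of Seidenberg and Cano. In higher dimensions, the program was developed for algebraically integrable foliations in \cite{CHLX23,LMX24,CHL+24}, and for smooth corank one foliations by Cascini and Spicer \cite{CS26}. Chen, Liu, and Wang \cite{CLW24} proved that flops connect the minimal models of an algebraically integrable foliation. They also explained how, on threefolds, the general case reduces to a minimal model program for generalized foliated quadruples.

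\medskip

\noindent\textbf{Minimal models of foliations on K\"ahler varieties.} Hacon and Xie \cite{HX26} recently extended \cite{BCHM10} to compact K\"ahler varieties. We prove the counterpart of their theorem for corank one foliations. The terminology is recalled in Section \ref{sec: prelim}.

\begin{thm}\label{thm: cone}
Let $X$ be a strongly $\Qq$-factorial klt compact K\"ahler variety of dimension $n\geq 2$, and let $(X,\Ff,B,\bbeta)$ be an lc generalized foliated quadruple of corank one. Put $K:=K_\Ff+B+\bbeta_X$.
\begin{enumerate}
\item If $\omega$ is a K\"ahler class and $K+\omega$ is nef, then $K+\omega$ is semi-ample: it is the pullback of a K\"ahler class by a contraction $X\to Z$.
\item We have $\NA(X)=\NA(X)_{K\geq0}+\sum_j\Rr_{\geq0}[C_j]$, where the $C_j$ are rational curves with $0<-K\cdot C_j\leq 2n$. For every K\"ahler class $\omega$, only finitely many of these rays are $(K+\omega)$-negative.
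\item Every $K$-negative extremal ray has a contraction $X\to Z$ onto a compact K\"ahler variety. If the contraction is small, its flip exists. The assumptions of the theorem are preserved by divisorial contractions and flips.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm: mm}
In the setting of Theorem \ref{thm: cone}, let $\omega$ be a K\"ahler class. Then there is a $(K+\omega)$-MMP with scaling of $\omega$ which terminates. It ends with a good minimal model if $K+\omega$ is pseudo-effective, and with a Mori fiber space otherwise. In particular, if $K$ is not pseudo-effective, then some $K$-MMP ends with a Mori fiber space.
\end{thm}

These results give the K\"ahler analogue, in corank one, of the flop theorems of \cite{Kaw08,CLW24}.

\begin{thm}\label{thm: flop}
Let $(X,\Ff,B)$ be an lc foliated triple of corank one, where $X$ is a compact K\"ahler manifold and $B$ is a $\Qq$-divisor. Let $X\dashrightarrow X_1$ and $X\dashrightarrow X_2$ be two $(K_\Ff+B)$-MMPs which end with minimal models. Then $X_1\dashrightarrow X_2$ is a composition of $(K_{\Ff_1}+B_1)$-flops.
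\end{thm}

The central result compares foliated adjoint classes with usual ones.

\begin{thm}\label{thm: reduction}
In the setting of Theorem \ref{thm: cone}, let $\omega$ be a K\"ahler class such that $K+\omega$ is nef, and let $0<\eta<1$. Then there are $m>0$ and a gklt pair $(X,\Delta+\bgamma)$ such that
$$m(K+\omega)=K_X+\Delta+\bgamma_X+(1-\eta)\omega .$$
\end{thm}

\begin{rem}
The proofs do not use that $\Ff$ is closed under the Lie bracket. In corank $q\geq2$, they apply to $uK_\Ff+(1-u)K_X$ for $0<u<1/q$, but they do not reach $K_\Ff$ itself. See Section \ref{sec: further}.
\end{rem}

\medskip

\noindent\textit{Sketch of the proofs.} Assume that $B=0$ and $\bbeta=0$, and write $K_\Ff=K_X-L$, where $L$ is the conormal sheaf. Following \cite{CS21,LMX24}, we want to realize each foliated step as a step of a usual MMP. As in \cite{CHL+24}, the class $\omega$ lets us replace $K_\Ff$ by $K_X-tL$ with $t<1$. The earlier works build the auxiliary pair from separatrices or from a fibration, and we have neither. Instead, for a big class $\xi=K_X-tL+\omega$ we prove the following inequality between minimal multiplicities:
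\begin{equation}\label{eq: intro}
\sigma_E(K_X+\omega+s\xi)\geq s\,\sigma_E(\xi)-A_X(E).
\end{equation}
Here $s>0$, and $A_X(E)$ is the log discrepancy of a divisor $E$ over $X$. If $\xi$ had a canonical model, then \eqref{eq: intro} would say that this model is lc. The pair in Theorem \ref{thm: reduction} then comes from a current in the class $s\xi$.

To prove \eqref{eq: intro}, we take a Fujita approximation $M$ of $\xi$ on a log resolution $W$, with a reduced boundary $\Sigma$. Let $P_s$ be the nef class obtained from a usual $(K_W+\Sigma+\omega+sM)$-MMP. The failure of \eqref{eq: intro} is measured by $g(s)=\Theta\cdot P_s^{n-1}$, for an effective divisor $\Theta$ supported on $\Sigma$. There are two estimates.
\begin{itemize}
\item The orthogonality of Zariski decompositions, proved in \cite{BDPP13} for divisors and by Tosatti \cite{Tos26} in the K\"ahler case, gives $g(s)=O(s^{n-2})$.
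\item A slope inequality on the components of $\Sigma$, proved by the method of Enoki \cite{Eno88} and Guenancia \cite{Gue16}, forces a nonzero $g$ to grow at least like $s^{n-1-t}$.
\end{itemize}
Since $t<1$, the function $g$ must tend to zero as the approximation improves. This yields \eqref{eq: intro}.

\section{Preliminaries}\label{sec: prelim}

Our conventions on the K\"ahler MMP are those of \cite{HX26}. A \emph{class} on $X$ is an element of $H^{1,1}_{\rm BC}(X,\Rr)$. We call $X$ \emph{strongly $\Qq$-factorial} if every reflexive sheaf of rank one is a $\Qq$-line bundle, and we use the same letter for such a sheaf and its class. Resolutions are projective. We often omit pullbacks from the notation, and $\mult_E$ of a divisor is computed after pulling it back to a model containing $E$.

\subsection{Minimal multiplicities and volumes}

For a pseudo-effective class $\zeta$ and a prime divisor $E$ over $X$, let $\sigma_E(\zeta)$ be the minimal multiplicity of \cite{Bou04}, computed on a resolution containing $E$. If $\zeta$ is big, this is the generic Lelong number along $E$ of a current with minimal singularities. If $\zeta$ is not pseudo-effective, put $\sigma_E(\zeta)=+\infty$. On a given resolution we write $N_\sigma(\zeta)=\sum_E\sigma_E(\zeta)E$.

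The function $\sigma_E$ is homogeneous and subadditive, and it vanishes on nef classes. On an effective divisor it is at most $\mult_E$. Let $\zeta$ be big, let $\pi$ be a resolution, let $F\geq0$ be $\pi$-exceptional, and let $0\leq N\leq N_\sigma(\pi^*\zeta)$. Then
\begin{equation}\label{eq: sigma}
\sigma_E(\pi^*\zeta+F-N)=\sigma_E(\zeta)+\mult_E(F-N),\qquad \vol(\pi^*\zeta+F-N)=\vol(\zeta).
\end{equation}

We use the following results on a compact K\"ahler manifold of dimension $n$.
\begin{enumerate}
\item[(V1)] (Demailly \cite{Dem92}.) Let $\zeta$ be big and $\kappa$ K\"ahler. Then $\zeta+\kappa$ contains a positive current with analytic singularities which is no more singular than a current with minimal singularities in $\zeta$. Resolving it gives $\zeta+\kappa=M+J$ with $M$ nef, $J\geq0$, and $\mult_EJ\leq\sigma_E(\zeta)$ for all $E$.
\item[(V2)] (Hodge index and Khovanskii--Teissier inequalities.) Let $P$ be nef and big. Then $(\zeta^2\cdot P^{n-2})P^n\leq(\zeta\cdot P^{n-1})^2$ for every class $\zeta$. If $\zeta$ is big, then $\vol(\zeta)^{1/n}(P^n)^{(n-1)/n}\leq\zeta\cdot P^{n-1}$.
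\item[(V3)] (Tosatti \cite{Tos26}.) For nef classes $\alpha_1,\alpha_2$ we have $\vol(\alpha_1-\alpha_2)\geq\alpha_1^n-n\alpha_1^{n-1}\cdot\alpha_2$. The volume is $C^1$ on the big cone, with differential $n\langle\zeta^{n-1}\rangle$ at $\zeta$. In particular, its differential is bounded on bounded sets.
\item[(V4)] Let $E$ be a prime divisor and $x\geq0$. If $\vol(\zeta-xE)=\vol(\zeta)>0$, then $\sigma_E(\zeta)\geq x$. Indeed, adding $x[E]$ to a current with minimal singularities in $\zeta-xE$ gives a current of full mass in $\zeta$. By \cite{DDL18}, such a current has the same Lelong numbers as one with minimal singularities.
\end{enumerate}

\subsection{Generalized pairs}

A generalized pair $(X,\Delta+\bbeta)$ on a strongly $\Qq$-factorial K\"ahler variety consists of an $\Rr$-divisor $\Delta\geq0$ and a nef class $\bbeta_W$ on a resolution $W$, whose pushforward $\bbeta_X$ is a class on $X$. Write
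$$K_W+\Delta_W+\bbeta_W=\pi^*(K_X+\Delta+\bbeta_X).$$
The log discrepancy of $E$ is $A(E)=1-\mult_E\Delta_W$, where $W$ is chosen to contain $E$. The pair is gklt if $A>0$ and glc if $A\geq0$. If it is gklt and $F$ is a divisor on a resolution, then $|\mult_EF|\leq C\cdot A(E)$ with $C$ independent of $E$.

\begin{thm}[{\cite[Theorems 1.2--1.5, Corollary 1.8]{HX26}}]\label{thm: HX}
Let $(X,\Delta+\bbeta)$ be a strongly $\Qq$-factorial compact K\"ahler gklt pair, and put $D=K_X+\Delta+\bbeta_X$.
\begin{enumerate}
\item Every $D$-negative extremal ray of $\NA(X)$ is spanned by a rational curve $C$ with $-D\cdot C\leq2\dim X$.
\end{enumerate}
Assume moreover that $\Delta+\bbeta_X$ is big.
\begin{enumerate}
\item[(2)] If $D$ is nef, then it is semi-ample.
\item[(3)] Every $D$-negative extremal ray has a contraction onto a compact K\"ahler variety, and flips exist. Divisorial contractions and flips preserve strongly $\Qq$-factorial K\"ahler gklt pairs.
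\item[(4)] If $\omega$ is modified K\"ahler and $D+\omega$ is nef, then there is a $D$-MMP with scaling of $\omega$ which ends with a good minimal model or a Mori fiber space.
\end{enumerate}
\end{thm}

Part (4) also applies to a log smooth pair with coefficients at most $1$ whose nef part is a K\"ahler class. To see this, move a small multiple of the boundary into the nef part.

We call the divisorial contractions and flips in (3) \emph{steps}. Let $\phi:X\dashrightarrow X'$ be the step associated with the ray $\Rr_{\geq0}[C]$. Classes trivial on $C$ descend to the base of the contraction, so every class $\zeta$ on $X$ has a strict transform $\phi_*\zeta$. By the negativity lemma, on a common resolution we have
\begin{equation}\label{eq: step}
\zeta=\phi_*\zeta-(\zeta\cdot C)E_\phi .
\end{equation}
Here $E_\phi\geq0$ is nonzero, exceptional over $X'$, and independent of $\zeta$.

\subsection{Foliations}

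Let $L\subset\Omega^p_S$ be a saturated invertible subsheaf on a manifold $S$. For a prime divisor $G=\{z=0\}$, put $\iota(G)=1$ if a local generator $\Omega$ of $L$ restricts to the zero form on $G$, and $\iota(G)=0$ otherwise. At a general point of $G$, the saturation of $L$ in $\Omega^p_S(\log G)$ is generated by $z^{-\iota(G)}\Omega$.

Now let $\Ff\subset T_X$ be a foliation of corank $q$ on a strongly $\Qq$-factorial variety, with $1\leq q<\dim X$. On any bimeromorphic model $Y$, let $L_Y\subset\Omega_Y^{[q]}$ be the determinant of the conormal sheaf of the induced foliation. Thus $K_{\Ff_Y}=K_Y-L_Y$, and $\iota(E)=1$ exactly when $E$ is invariant. For a reduced divisor $\Sigma$ on $Y$, put
$$L_Y^\Sigma:=L_Y+\sum_{E\subset\Sigma}\iota(E)E\ \subset\ \Omega_Y^{[q]}(\log\Sigma).$$
For a prime divisor $E$ on a resolution $\pi:W\to X$, put
$$\ell(E):=\mult_E(L_W-\pi^*L_X)+\iota(E).$$

\begin{defn}
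A \emph{generalized foliated quadruple} $(X,\Ff,B,\bbeta)$ consists of a foliation $\Ff$ and a generalized pair $(X,B+\bbeta)$. It is a \emph{foliated triple} if $\bbeta=0$. It is \emph{lc} if the log discrepancies of $(X,B+\bbeta)$ satisfy $A(E)\geq\ell(E)$ for all $E$ over $X$.
\end{defn}

This is the usual condition $a(E,\Ff,B,\bbeta)\geq-\epsilon_\Ff(E)$, since $\epsilon_\Ff=1-\iota$.

\begin{lem}\label{lem: ell}
If $X$ is klt, then $\ell(E)\geq0$ for all $E$.
\end{lem}
\begin{proof}
Work locally, and let $X'\to X$ be the index one cover of $L_X$. It is \'etale in codimension one, so $X'$ is klt. A generator of the pullback of $L_X$ is a reflexive form, and it is holomorphic on every resolution of $X'$ by \cite{KS21}. If $E'$ lies over $E$, then $\Omega^q(\log E)$ pulls back to $\Omega^q(\log E')$ at a general point of $E'$. Hence $\ell(E)$ is a positive multiple of the vanishing order of this generator as a logarithmic form along $E'$.
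\end{proof}

\subsection{Slope inequalities}

The next lemma adapts the argument of \cite{Eno88,Gue16} to allow a nef part.

\begin{lem}\label{lem: slope}
Let $S$ be a compact K\"ahler manifold of dimension $d\geq1$. Let $B=\sum b_iB_i$ be a simple normal crossing divisor with $b_i\leq1$, and let $N$ be a nef class. Assume that $P=K_S+B+N$ is nef, and that $B_i\cdot P^{d-1}=0$ whenever $b_i<0$. Then every saturated invertible subsheaf $L\subset\Omega_S^p$ satisfies
$$\Big(L+\sum\iota(B_i)b_iB_i\Big)\cdot P^{d-1}\leq\frac pd\,P^d .$$
\end{lem}
\begin{proof}
Write $B=B^+-F$, where $B^+$ and $F$ are effective with no common component. Fix a K\"ahler form $\omega_0$, and smooth metrics on $L$ and on the $\mathcal O(B_i)$. Let $s_i$ be the section defining $B_i$.

Given $\eta>0$, choose $0<\eta'<\min\{\eta,1\}$ such that $N+\eta'B^++\eta\omega_0$ contains a K\"ahler form $\theta$. Put $c_i=(1-\eta')\max\{b_i,0\}$ and $P_\eta=P+\eta\omega_0$. For $0<\epsilon\leq1$, the form
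$$\chi_\epsilon=\sum_{b_i<0}|b_i|\big(c_1(B_i)+dd^c\log(|s_i|^2+\epsilon)\big)$$
represents $F$. There is a constant $C$, independent of $\epsilon$, such that
$$\gamma_\epsilon:=\chi_\epsilon+C\rho_\epsilon\omega_0\geq0,\qquad\text{where }\rho_\epsilon=\sum_{b_i<0}\frac{\epsilon}{|s_i|^2+\epsilon}.$$

By \cite{GP16}, there is a K\"ahler metric $\omega_\epsilon\in P_\eta$ with cone singularities along $\sum c_iB_i$ such that
$$\Ric\omega_\epsilon=-\omega_\epsilon+\theta-\chi_\epsilon\quad\text{on }S\setminus\Supp B^+.$$
Its potential $\varphi_\epsilon$ solves
$$\omega_\epsilon^d=e^{\varphi_\epsilon}\prod_{b_i<0}(|s_i|^2+\epsilon)^{|b_i|}\prod|s_i|^{-2c_i}\,dV$$
for a fixed smooth volume form $dV$. By the comparison principle and \cite{Kol98}, $\varphi_\epsilon$ is bounded independently of $\epsilon$. The Chern--Levine--Nirenberg inequality therefore bounds $\int|\log|s_i|^2|\,\omega_0\wedge\omega_\epsilon^{d-1}$ uniformly. For $\epsilon<1$ we have $\epsilon/(|s_i|^2+\epsilon)\leq\sqrt\epsilon+2|\log|s_i|^2|/|\log\epsilon|$. Hence
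\begin{equation}\label{eq: gamma}
\lim_{\epsilon\to0}\int\gamma_\epsilon\wedge\omega_\epsilon^{d-1}=F\cdot P_\eta^{d-1}.
\end{equation}

Let $\Omega\in H^0(S,\Omega^p_S\otimes L^{-1})$ be the inclusion, and write $\Omega=\sum a_Idz_I$ in coordinates adapted to $B$. If $\iota(B_i)=1$ and $i\notin I$, then $z_i$ divides $a_I$. Since $|dz_i|^2_{\omega_\epsilon}$ is comparable to $|z_i|^{2c_i}$, the function
$$v=\log|\Omega|^2_{\omega_\epsilon}-\sum\iota(B_i)c_i\log|s_i|^2$$
is bounded above.

Let $\lambda$ be the curvature form of $L+\sum\iota(B_i)c_iB_i$, and take traces with respect to $\omega_\epsilon$. Since $-\Ric\omega_\epsilon\leq\omega_\epsilon+\gamma_\epsilon$, the Bochner formula gives
$$\tr dd^cv\geq h:=\tr\lambda-p-\tr\gamma_\epsilon$$
away from $\Supp B^+$ and the zeros of $\Omega$. The function $h$ is bounded. For $\delta>0$, the function $v_\delta=\log(e^v+\delta)$ is bounded and smooth on $S\setminus\Supp B^+$, and $\tr dd^cv_\delta\geq he^v/(e^v+\delta)$.

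We integrate this against the usual $\log\log$ cut-off functions, whose Laplacians tend to zero in $L^1$ for a conic metric \cite{CGP13}. Letting $\delta\to0$ gives $\int h\,\omega_\epsilon^d\leq0$, that is,
$$d\,[\lambda]\cdot P_\eta^{d-1}\leq p\,P_\eta^d+d\int\gamma_\epsilon\wedge\omega_\epsilon^{d-1}.$$
Now let $\epsilon\to0$, using \eqref{eq: gamma}, and then let $\eta\to0$.
\end{proof}

\begin{lem}\label{lem: boundary}
Let $Y$ be a strongly $\Qq$-factorial klt compact K\"ahler variety of dimension $n\geq2$ with a foliation of corank $q$. Let $(Y,\Delta+\bbeta)$ be a glc pair such that $P=K_Y+\Delta+\bbeta_Y$ is nef, and let $\Sigma\leq\lfloor\Delta\rfloor$ be reduced. Then:
\begin{enumerate}
\item $L_Y^\Sigma\cdot P^{n-1}\leq\frac qnP^n$.
\item $L_Y^\Sigma\cdot E\cdot P^{n-2}\leq\frac q{n-1}E\cdot P^{n-1}$ for every component $E$ of $\Sigma$.
\end{enumerate}
\end{lem}
\begin{proof}
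Take a log resolution $f:V\to Y$ to which $\bbeta$ descends, and write $f^*P=K_V+B+\bbeta_V$. The negative part of $B$ is exceptional, so (1) follows from Lemma \ref{lem: slope} on $V$.

For (2), let $S$ be the strict transform of $E$, and write $(B-S)|_S=\sum b_GG$. Then $f^*P|_S=K_S+\sum b_GG+\bbeta_V|_S$. A generator of $L_Y^\Sigma$ induces a nonzero $p$-form on $E$. This is its restriction if $\iota(E)=0$, with $p=q$, and its residue if $\iota(E)=1$, with $p=q-1$. These forms determine a saturated invertible sheaf $L'\subset\Omega_S^p$, and an identity of $\Qq$-line bundles
$$f^*L_Y^\Sigma|_S=L'+\sum c_GG.$$
Divisors $G$ which are exceptional over $E$ satisfy $G\cdot P^{n-2}=0$. By Lemma \ref{lem: slope} on $S$, it suffices to show that every other $G$ satisfies
\begin{equation}\label{eq: diff}
b_G\geq0\quad\text{and}\quad c_G\leq\iota(G)b_G,
\end{equation}
where $\iota(G)$ refers to $L'$.

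Klt spaces have quotient singularities in codimension two \cite{GK20}. Thus, near a general point of $f(G)$, there is a finite cover $U\to Y$, \'etale in codimension one, with $U$ smooth. The preimage $\Sigma_U$ of $\Sigma$ is lc, so we may assume that it has normal crossings. Choose a branch $E_U$ of $\Sigma_U$ and a divisor $G_U=\{w=0\}\subset E_U$ lying over $G\subset S$, and let $r$ be the ramification index. Put $\delta=1$ if a second branch of $\Sigma_U$ contains $G_U$, and $\delta=0$ otherwise. Since $\Delta\geq\Sigma$ and $\bbeta$ is nef, adjunction and the negativity lemma give
$$rb_G\geq r-1+\delta.$$

A generator of the pullback of $L_Y^\Sigma$ is a section of $\Omega^q_U(\log\Sigma_U)$. It therefore induces a section of $\Omega^p_{E_U}(\log\delta G_U)$. Up to a unit, this section is $w^{-rc_G}$ times the pullback of a generator of $L'$. As a section of $\Omega^p_{E_U}(\log\delta G_U)$, the latter pullback vanishes along $G_U$ to order exactly $\iota(G)(r-1+\delta)$. Hence $rc_G\leq\iota(G)(r-1+\delta)$, and \eqref{eq: diff} follows.
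\end{proof}

\section{Proof of the main theorems}\label{sec: proof}

\begin{nota}
In this section, $X$ is a strongly $\Qq$-factorial klt compact K\"ahler variety of dimension $n\geq2$ with a foliation of corank $q$. Given a generalized pair $(X,\Delta+\bbeta)$, we denote its log discrepancy by $A$ and put
$$D:=K_X+\Delta+\bbeta_X,\qquad D_t:=D-tL_X.$$
\end{nota}

\subsection{The main estimate}

\begin{thm}\label{thm: key}
Let $0<t<1/q$. Assume that $A\geq t\ell$ and that $\xi:=D_t$ is big. Then for every $s>0$ and every prime divisor $E_0$ over $X$,
$$\sigma_{E_0}(D+s\xi)\geq s\,\sigma_{E_0}(\xi)-A(E_0).$$
\end{thm}
\begin{proof}
By Lemma \ref{lem: ell} we have $A\geq0$, so we may assume that $\sigma_{E_0}(\xi)>0$. By subadditivity of $\sigma_{E_0}$, it suffices to treat $s\gg0$.

\medskip\noindent\textbf{Step 1.} We approximate $\xi$.

On a resolution of $X$, the class $\xi$ contains a K\"ahler current with analytic singularities exactly along its non-K\"ahler locus \cite{Bou04}. Resolving this current gives a log resolution $W_0$ of $(X,\Delta)$, which contains $E_0$ and to which $\bbeta$ descends, with
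$$\xi=H+G.$$
Here $H$ is K\"ahler and $G\geq0$ has simple normal crossings with $\Delta$. The support of $G$ is the non-K\"ahler locus of $\xi$ on $W_0$. It contains $E_0$, and by \eqref{eq: sigma} it contains every divisor exceptional over $X$.

If $G_i$ is a component of $G$, then $\sigma_{G_i}(\xi-\delta H)>0$ for all small $\delta>0$, by (V1). So the derivative of $\vol$ at $\xi-\delta H$ in the direction $G_i$ is zero. Letting $\delta\to0$ and using (V3), we get
\begin{equation}\label{eq: flat}
\vol(\xi+xG)=\vol(\xi)+o(x).
\end{equation}

For $0<\epsilon<1/2$, there is a log resolution $W\to W_0$, isomorphic outside $G$, on which
\begin{equation}\label{eq: fujita}
\xi=M+J,\qquad M\text{ is K\"ahler},\qquad N_\sigma(\xi)\leq J\leq(1-\epsilon)N_\sigma(\xi)+\epsilon G\leq G.
\end{equation}
Indeed, write $\xi=\big((1-\frac\epsilon2)\xi+\frac\epsilon4H\big)+\frac\epsilon4H+\frac\epsilon2G$ and apply (V1) to the first summand. Then move a small exceptional divisor from the nef part to the effective part. There is room for this, because $H+\delta G$ is K\"ahler for some $\delta>0$, and hence $N_\sigma(\xi)\leq(1-\delta)G$.

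From now on, all constants are independent of $\epsilon$. Since $M-(1-\epsilon)(\xi-N_\sigma(\xi))$ is pseudo-effective, we have $M^n\geq(1-\epsilon)^n\vol(\xi)$. Write $G$ as a difference of two K\"ahler classes on $W_0$. The Morse inequality in (V3) then gives, for $0<x<1$,
$$\vol(\xi+xG)\geq\vol(M+xG)\geq M^n+nx\,G\cdot M^{n-1}-Cx^2.$$
Together with \eqref{eq: flat}, this shows that
\begin{equation}\label{eq: orth}
\lim_{\epsilon\to0}G\cdot M^{n-1}=0.
\end{equation}

\medskip\noindent\textbf{Step 2.} We construct $P_s$ and $g(s)$.

Let $\Sigma$ be the reduced preimage of $G$ on $W$. Let $\Delta'$ be the sum of $\Sigma$ and the part of the strict transform of $\Delta$ not contained in $\Sigma$. Then
$$\Gamma:=K_W+\Delta'+\bbeta_W=D+\sum_{E\subset\Sigma}A(E)E,\qquad L_W^\Sigma=L_X+\sum_{E\subset\Sigma}\ell(E)E.$$
Define $\Gamma_0$ on $W_0$ in the same way. Then $\Gamma=\Gamma_0+R$, where $R\geq0$ is exceptional over $W_0$. Put
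$$\Theta:=J+\sum_{E\subset\Sigma}\big(A(E)-t\ell(E)\big)E.$$
This divisor is supported on $\Sigma$ and satisfies $\Theta\geq J\geq0$. Its class is
\begin{equation}\label{eq: theta}
\Theta=\Gamma-tL_W^\Sigma-M.
\end{equation}

Fix $b\geq1$ such that $bH\pm\Gamma_0$ are K\"ahler. For $s\geq2b$, the class $Q_s:=\Gamma_0+bH+(s-b)M$ is K\"ahler, and
\begin{equation}\label{eq: Q}
\Gamma+sM=Q_s+b(G-J)+R.
\end{equation}
In particular $\Gamma+2bM$ is big. By Theorem \ref{thm: HX}(4), there is a terminating $(\Gamma+2bM)$-MMP with scaling of $M$. It divides $[2b,+\infty)$ into finitely many intervals. To each interval corresponds a strongly $\Qq$-factorial klt model $Y$, on which $\Gamma_Y+sM_Y$ is the nef adjoint class of a glc pair whose boundary contains $\Sigma_Y$.

Let $P_s$ be the pullback of $\Gamma_Y+sM_Y$ to a common resolution of all these models. Then
$$\Gamma+sM=P_s+F_s,\qquad F_s=N_\sigma(\Gamma+sM),\qquad F_s\cdot P_s^{n-1}=0.$$
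The class $P_s$ is continuous and piecewise affine in $s$. Define
$$g(s):=\Theta\cdot P_s^{n-1}=\Theta_Y\cdot(\Gamma_Y+sM_Y)^{n-1}\geq0.$$
By \eqref{eq: Q}, there is a constant $c>0$ with $P_s^n\geq Q_s^n\geq cs^n$.

\medskip\noindent\textbf{Step 3.} We show that
\begin{equation}\label{eq: upper}
g(s)\leq C\big(s^{n-2}+s^{n-1}G\cdot M^{n-1}\big)\qquad\text{for }2b\leq s\leq1/\epsilon.
\end{equation}

We have $\Gamma+sM+sJ=\Gamma_0+s\xi+R$ and $(s+b)\xi=(\Gamma_0+s\xi)+(bH-\Gamma_0)+bG$. Hence, on the common resolution,
$$F_s+sJ\geq R+N_\sigma(\Gamma_0+s\xi)\geq R+(s+b)N_\sigma(\xi)-bG.$$
By \eqref{eq: fujita} we have $sJ\leq sN_\sigma(\xi)+G$. Thus
$$R\leq F_s+(b+1)G.$$
This has two consequences. First, $\ell\geq0$ implies $\Theta\leq R+CG$, so
$$g(s)\leq C\,G\cdot P_s^{n-1}.$$
Second, consider $Z:=b(G-J)+R-F_s$, which represents $P_s-Q_s$. It is effective by \eqref{eq: Q}, because $Q_s$ is nef. So $0\leq Z\leq(2b+1)G$.

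Fix a K\"ahler class $\kappa$ on $W_0$ such that $\kappa-G$ and $\kappa-\xi$ are nef. Then $\kappa-M$, $Cs\kappa-Q_s$ and $Cs\kappa-P_s$ are pseudo-effective. Put $T=\sum_{i=0}^{n-2}P_s^iQ_s^{n-2-i}$, a sum of products of nef classes. We obtain
$$G\cdot P_s^{n-1}-G\cdot Q_s^{n-1}=G\cdot Z\cdot T\leq\kappa\cdot Z\cdot T\leq(2b+1)\kappa^2\cdot T\leq Cs^{n-2}.$$
Expanding $Q_s$ gives $G\cdot Q_s^{n-1}\leq s^{n-1}G\cdot M^{n-1}+Cs^{n-2}$. This proves \eqref{eq: upper}.

\medskip\noindent\textbf{Step 4.} We show that $\lim_{\epsilon\to0}g(s)=0$ for each fixed $s\gg0$.

In the interior of the interval corresponding to $Y$, we have $g'=(n-1)\Theta_Y\cdot M_Y\cdot P_s^{n-2}$. By \eqref{eq: theta},
$$\Theta_Y=P_s-(s+1)M_Y-tL_Y^{\Sigma_Y}.$$
Intersect this with $\Theta_Y\cdot P_s^{n-2}$. Apply (V2) on the left, and apply Lemma \ref{lem: boundary}(2) to each component of $\Theta_Y$ on the right. We get
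$$\frac{g^2}{P_s^n}\geq\Theta_Y^2\cdot P_s^{n-2}\geq g-\frac{s+1}{n-1}\,g'-\frac{qt}{n-1}\,g.$$
Equivalently,
\begin{equation}\label{eq: ode}
(s+1)g'\geq\Big(n-1-qt-(n-1)\frac g{P_s^n}\Big)g.
\end{equation}

Since $qt<1$, we may fix $\nu$ with $n-2<\nu<n-1-qt$. Let $S$ be large. By \eqref{eq: orth} and \eqref{eq: upper}, for all sufficiently small $\epsilon$ we have $g(s)\leq2Cs^{n-2}$ on $[2b,S]$. On this interval $g/P_s^n\leq2Cc^{-1}s^{-2}$. So there is $s_1$, independent of $S$ and $\epsilon$, such that $(s+1)g'\geq\nu g$ on $[s_1,S]$. Since $g$ is continuous, integration gives
$$\limsup_{\epsilon\to0}g(s)\leq\Big(\frac{s+1}{S+1}\Big)^\nu\cdot2CS^{n-2}\qquad\text{for }s_1\leq s\leq S.$$
The right side tends to $0$ as $S\to+\infty$.

\medskip\noindent\textbf{Step 5.} We conclude.

Fix $s\geq s_1$. Put $\zeta=\Gamma_0+s\xi$ and $x=s\,\sigma_{E_0}(\xi)$. The difference $\Gamma+sM+s\Theta-\zeta=R+s(\Theta-J)$ is effective. By (V2),
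$$\vol(\zeta)^{1/n}(P_s^n)^{(n-1)/n}\leq P_s^n+s\,g(s).$$
On the other hand, $\Gamma+sM=\zeta+R-sJ$, where $R$ is exceptional over $W_0$ and $J\geq N_\sigma(\xi)$. Hence $P_s^n\leq\vol_{W_0}(\zeta-xE_0)$.

Letting $\epsilon\to0$ and using Step 4, we find $\vol(\zeta)=\vol(\zeta-xE_0)>0$. By (V4),
$$x\leq\sigma_{E_0}(\zeta)\leq\sigma_{E_0}(D+s\xi)+A(E_0).$$
This is the required inequality.
\end{proof}

\subsection{Admissible classes}

\begin{defn}\label{defn: adm}
A class $\xi$ on $X$ is \emph{admissible} if $\xi=D_u+\omega$, where $\omega$ is K\"ahler, $(X,\Delta+\bbeta)$ is gklt, and $A\geq t\ell$ for some $t$ with $0<u<t<1/q$. Given such a presentation, we put $m:=t/(t-u)$.
\end{defn}

\begin{prop}\label{prop: compare}
Let $\xi=D_u+\omega$ be admissible and pseudo-effective. Assume that $D_t+\omega$ is pseudo-effective.
\begin{enumerate}
\item If $\xi$ is nef and $0<\eta<1$, then $m\xi-(1-\eta)\omega$ is the adjoint class of a gklt pair on $X$.
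\item There are $\epsilon>0$, a resolution $\pi:W\to X$, a simple normal crossing boundary $B_W$ with $\lfloor B_W\rfloor=\Exc(\pi)$, and a K\"ahler class $\gamma$ on $W$ such that
$$K_W+B_W+\gamma=m\pi^*\xi+F-N.$$
Here $F\geq0$ has support $\Exc(\pi)$, and $0\leq N\leq N_\sigma(m\pi^*(\xi+\epsilon\omega))$.
\end{enumerate}
\end{prop}
\begin{proof}
Fix $0<\eta<1$. Put $s=m-1$, choose $0<\epsilon<\eta/s$, and let $\xi'=D_t+(1+\epsilon)\omega$. This class is big, and
$$D+(1+\epsilon)\omega+s\xi'=m(\xi+\epsilon\omega).$$
Adding $(1+\epsilon)\omega$ to the nef part does not change $A$. So Theorem \ref{thm: key} gives
\begin{equation}\label{eq: applied}
s\,\sigma_E(\xi')\leq A(E)+m\,\sigma_E(\xi+\epsilon\omega)\qquad\text{for all }E.
\end{equation}

For $c_0<1$ close to $1$, the class $\omega'=(\eta-s\epsilon)\omega+(1-c_0)s\xi'$ is K\"ahler, and
$$m\xi=D+(1-\eta)\omega+c_0s\xi'+\omega'.$$
On a fixed resolution, $\omega'$ is the sum of a K\"ahler class and an arbitrarily small effective exceptional divisor. By (V1) and \eqref{eq: applied}, we obtain $c\in(c_0,1)$, a log resolution $\pi:W\to X$, a nef class $M$ and a divisor $J\geq0$ on $W$ such that
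$$m\xi=D+(1-\eta)\omega+M+J,\qquad\mult_EJ\leq c\big(A(E)+m\,\sigma_E(\xi+\epsilon\omega)\big)\quad\text{for all }E.$$

Suppose that $\xi$ is nef. The pair with boundary $\Delta+\pi_*J$ and nef part $\bbeta_W+M$ has log discrepancies $A(E)-\mult_EJ\geq(1-c)A(E)>0$. This proves (1).

For (2), write $\pi^*D=K_W+\Delta_W+\bbeta_W$ and $\Delta_W+J=\sum e_EE$. Then $e_E<1+m\sigma_E(\xi+\epsilon\omega)$, and $e_E\geq0$ if $E$ is not exceptional. Put
$$n_E=\min\big\{m\,\sigma_E(\xi+\epsilon\omega),\ \max\{e_E,0\}\big\},\qquad N=\sum n_EE,$$
so that $e_E-n_E<1$. Give $B_W$ the coefficient $1$ along exceptional divisors and $e_E-n_E$ along the others. Choose a small exceptional divisor $F_0\geq0$ such that $\gamma:=\bbeta_W+M+(1-\eta)\pi^*\omega-F_0$ is K\"ahler. Then (2) holds with $F=\sum_{E\subset\Exc(\pi)}(1-e_E+n_E)E-F_0$.
\end{proof}

The extra assumption in Proposition \ref{prop: compare} is automatic.

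\begin{prop}\label{prop: psef}
If $\xi=D_u+\omega$ is admissible and pseudo-effective, then $D_t+\omega$ is pseudo-effective.
\end{prop}
\begin{proof}
Suppose not. After enlarging $\omega$ slightly, we may assume that $\xi$ is big. Let $v\in(u,t)$ be the largest number such that $D_v+\omega$ is pseudo-effective, and put $f(w)=\vol(D_w+\omega)$. Then $f$ is continuous, $f>0$ on $[u,v)$, and $f(v)=0$. By (V3),
\begin{equation}\label{eq: lip}
f(w)\leq C(v-w).
\end{equation}

Fix $w\in[u,v)$, and put $\zeta=D_w+\omega$ and $m=v/(v-w)$. Since $A\geq v\ell$, we may apply Proposition \ref{prop: compare}(2) with $(w,v)$ in place of $(u,t)$. Let $Y$ be a minimal model of $(W,B_W+\gamma)$ given by Theorem \ref{thm: HX}(4). Let $P$ be its nef adjoint class, and let $\Sigma$ be the strict transform of $\Exc(\pi)$ on $Y$. By \eqref{eq: sigma}, on a common resolution we have $m\zeta=P+N_\sigma(m\zeta)$ and $P^n=m^nf(w)$.

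Thus $\vol(m\zeta+xL_X)\geq\vol(P+xL_X)$ for all real $x$, with equality at $x=0$. The two functions therefore have the same derivative at $0$. By Lemmas \ref{lem: ell} and \ref{lem: boundary}(1),
$$-m^{n-1}f'(w)=n\,L_X\cdot P^{n-1}\leq n\,L_Y^\Sigma\cdot P^{n-1}\leq q\,m^nf(w).$$
So $f'/f\geq-qv/(v-w)$, and $f(w)/(v-w)^{qv}$ is non-decreasing. Since $qv<1$, this contradicts \eqref{eq: lip}.
\end{proof}

\begin{lem}\label{lem: preserve}
Let $\xi$ be admissible, and let $\phi:X\dashrightarrow X'$ be a composition of $\xi$-non-positive steps. Then $\phi_*\xi$ is admissible.
\end{lem}
\begin{proof}
Write $\xi=D_u+\omega$ as in Definition \ref{defn: adm}. On a common resolution we may write $\omega=\omega'+\kappa+F$. Here $\omega'$ is K\"ahler on $X'$, $\kappa$ is K\"ahler on the resolution, and $F\geq0$ is as small as we like and exceptional over $X$, hence over $X'$.

Consider the pair on $X'$ with boundary $\phi_*\Delta$ and nef part $\bbeta+\kappa$, and denote its data by $D'$, $A'$, $\ell'$. Then $\phi_*\xi=D'_u+\omega'$. By \eqref{eq: step}, for $F$ small there is $c>0$ such that
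$$A'(E)-u\ell'(E)\geq A(E)-u\ell(E)-\mult_EF\geq(1-u/t)A(E)-\mult_EF\geq cA(E).$$
Since $X'$ is klt, we have $\ell'\geq0$, so $A'>0$. Finally, $\ell'-\ell$ is given by the multiplicities of a fixed divisor on the resolution, so $\ell'\leq CA$. Hence $A'\geq t'\ell'$ for $t'>u$ close to $u$.
\end{proof}

\begin{thm}\label{thm: adm}
Let $\xi$ be an admissible class and $\kappa$ a K\"ahler class on $X$.
\begin{enumerate}
\item If $\xi$ is nef, then it is semi-ample.
\item There is a $\xi$-MMP with scaling of $\kappa$ which ends with a good minimal model or a Mori fiber space.
\end{enumerate}
\end{thm}
\begin{proof}
Part (1) follows from Propositions \ref{prop: compare}(1) and \ref{prop: psef} and Theorem \ref{thm: HX}(2).

For (2), put $\xi_\lambda=\xi+\lambda\kappa$, which is admissible for $\lambda\geq0$. We use the same letters for strict transforms, and we construct the MMP in rounds, starting from $X_0=X$. Given $X_i$, let $\lambda_i$ be the smallest $\lambda\geq0$ such that $\xi_\lambda$ is nef on $X_i$. By Lemma \ref{lem: preserve}, $\xi_{\lambda_i}$ is admissible on $X_i$. If $\lambda_i=0$, we are done by (1).

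Otherwise, by Propositions \ref{prop: compare}(1) and \ref{prop: psef}, a positive multiple of $\xi_{\lambda_i}$ is the sum of a gklt adjoint class and a K\"ahler class on $X_i$. The same then holds for $\xi_{\lambda_i-\delta}$ with $0<\delta\ll1$. The class $\kappa$ is modified K\"ahler on $X_i$. So Theorem \ref{thm: HX}(4) gives a terminating $\xi_{\lambda_i-\delta}$-MMP with scaling of $\kappa$. This is part of a $\xi$-MMP with scaling of $\kappa$, and its first scaling number is $\lambda_i$. It ends either with a Mori fiber space, and we are done, or with a model $X_{i+1}$ for which $\lambda_{i+1}<\lambda_i$.

Suppose that there are infinitely many rounds, and let $\lambda_\infty=\lim\lambda_i$. By \eqref{eq: step}, for $\lambda>\lambda_\infty$ we have
$$\sigma_E(\xi_\lambda)=\sum_\phi a_\phi\max\{\lambda_\phi-\lambda,0\}\mult_EE_\phi .$$
The sum runs over the steps $\phi$, where $\lambda_\phi$ is the scaling number of $\phi$ and $a_\phi>0$. Thus for every $i$ there is $E$ such that $\lambda\mapsto\sigma_E(\xi_\lambda)$ is not affine near $\lambda_i$.

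The class $\xi_{\lambda_\infty}$ is admissible and pseudo-effective on $X$, so Proposition \ref{prop: compare}(2) applies to it. Choose an exceptional divisor $F_1\geq0$ such that $\kappa_W=\pi^*\kappa-F_1$ is K\"ahler. Then
$$K_W+B_W+\gamma+mx\kappa_W=m\pi^*\xi_{\lambda_\infty+x}+(F-mxF_1)-N.$$
A terminating $(K_W+B_W+\gamma)$-MMP with scaling of $\kappa_W$ gives a single minimal model of the left side for all $x$ in some interval $[0,x_0]$. Hence every $\sigma_E$ of the left side is affine in $x$ on $(0,x_0]$. After shrinking $x_0$, we can apply \eqref{eq: sigma} to the right side. So every $\sigma_E(\xi_\lambda)$ is affine on $(\lambda_\infty,\lambda_\infty+x_0]$, a contradiction.
\end{proof}

\subsection{Corank one}

From now on $q=1$.

\begin{proof}[Proof of Theorems \ref{thm: reduction} and \ref{thm: mm}]
For $0<t<1$, consider the pair $(X,tB+t\bbeta)$. Its log discrepancy is at least $(1-t)A_X+t\ell$, where $A_X>0$ is the log discrepancy of $X$. So the pair is gklt and satisfies $A\geq t\ell$. For $0<u<t$ we have
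$$K+\omega=D_u+\omega',\qquad\text{where }\omega'=\omega+(1-t)(B+\bbeta_X)-(1-u)L_X.$$
As $u$ and $t$ tend to $1$, the class $\omega'$ tends to $\omega$. Hence $K+\omega$ is admissible for every K\"ahler class $\omega$.

For Theorem \ref{thm: reduction}, choose $u$ and $t$ such that $(1-\eta/2)\omega'-(1-\eta)\omega$ is K\"ahler. Apply Propositions \ref{prop: psef} and \ref{prop: compare}(1) with $\eta/2$, and add this K\"ahler class to the nef part.

Theorem \ref{thm: mm} is Theorem \ref{thm: adm}(2) with $\xi=K+\omega$ and $\kappa=\omega$. Every ray contracted in this MMP is $K$-negative. If $K$ is not pseudo-effective, we choose $\omega$ so small that $K+\omega$ is not pseudo-effective either.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: cone}]
Part (1) follows from Theorem \ref{thm: adm}(1).

Let $R$ be an exposed $K$-negative ray, so that $R=\NA(X)\cap\alpha^\perp$ for a nef class $\alpha$. After replacing $\alpha$ by a large multiple, $\omega:=\alpha-K$ is positive on $\NA(X)\setminus\{0\}$, hence K\"ahler. By Theorem \ref{thm: reduction}, $m\alpha-(1-\eta)\omega$ is a gklt adjoint class. By Theorem \ref{thm: HX}(1), $R$ contains a rational curve $C$ with
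$$-K\cdot C=\omega\cdot C\leq2n/(1-\eta).$$
Curves of bounded K\"ahler degree have only finitely many classes. Letting $\eta\to0$, we may therefore assume that $-K\cdot C\leq2n$.

For the same reason, for any K\"ahler class $\omega_0$ only finitely many exposed rays are $(K+\omega_0)$-negative. Every extremal ray is a limit of exposed rays by Straszewicz's theorem. So every $K$-negative extremal ray is exposed. Since $\NA(X)$ is spanned by its extremal rays, (2) follows.

The ray $R$ is also negative for $m\alpha-\frac12(1-\eta)\omega$, which is the adjoint class of a gklt pair with big nef part. By Theorem \ref{thm: HX}(3), its contraction and flip exist, and they preserve the assumptions on $X$. By \eqref{eq: step}, the discrepancies of $(X,\Ff,B,\bbeta)$ do not decrease. This proves (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: flop}]
We follow the strategy of \cite{Kaw08,CLW24}. Put $K=K_\Ff+B$, and let $K_i$ be its strict transform on $X_i$. Since $X$ is smooth, it has the following property.
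\begin{itemize}
\item[$(*)$] Every class on a resolution is the sum of a pullback and an exceptional $\Rr$-divisor.
\end{itemize}
By \eqref{eq: step}, this property is preserved by steps.

On a common resolution write $K=K_i+Z_i$. The negativity lemma gives $Z_1=Z_2=:Z$. The divisors contracted by either MMP are the components of the pushforward of $Z$ to $X$. Hence $X_1\dashrightarrow X_2$ is small.

Let $h$ be a K\"ahler class on $X_2$, and let $h_1$ be its strict transform on $X_1$. By $(*)$, both are strict transforms of one class on $X$. All steps of both MMPs are $K$-negative, so \eqref{eq: step} shows that $h_1-h$ is represented by an exceptional divisor bounded above by a multiple of $Z$. After scaling $h$, this divisor is at most $Z$. Since $(X,\Ff,B)$ is lc, it follows that $(X_1,\Ff_1,B_1,h)$ is lc, where $h$ is regarded as a nef part.

Choose a K\"ahler class $\omega$ on $X_1$ so small that the strict transform of $H:=h_1+\omega$ on $X_2$ is K\"ahler. Let $r>0$ be an integer such that $rK_1$ is a line bundle, and fix $0<s<1/(1+2nr)$. By Theorem \ref{thm: mm}, there is a terminating $(K_1+sH)$-MMP $X_1\dashrightarrow Y$. The strict transform of $K_1+sH$ on $X_2$ is K\"ahler. So this MMP consists of flips, and the negativity lemma gives a small morphism $Y\to X_2$. By $(*)$, a K\"ahler class on $Y$ is a pullback from $X_2$. Thus $Y=X_2$.

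It remains to show that each flip is $K_1$-trivial. The first ray is $(K_1+H)$-negative because $K_1$ is nef. By Theorem \ref{thm: cone}(2), it contains a curve $C$ with $(K_1+H)\cdot C\geq-2n$. If $K_1\cdot C>0$, then
$$(K_1+sH)\cdot C\geq(1-s)/r-2ns>0,$$
a contradiction. So $K_1\cdot C=0$.

The flipping contraction is one for a gklt pair, so locally over its base it is projective and of Fano type. By the relative base-point-free theorem \cite{Nak87}, the line bundle $rK_1$ descends to the base. Hence it is again a nef line bundle after the flip. The quadruple with nef part $h+\omega$ also stays lc, so the argument repeats.
\end{proof}

\section{Further discussions}\label{sec: further}

\subsection{Higher corank}

Theorem \ref{thm: adm} holds in every corank. For adjoint foliated structures it gives the following.

\begin{thm}\label{thm: higher}
Let $(X,\Ff,B,\bbeta)$ be an lc generalized foliated quadruple of corank $q$ on a strongly $\Qq$-factorial klt compact K\"ahler variety, and let $0<u<1/q$. Then for every K\"ahler class $\omega$, the class
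$$\xi=u(K_\Ff+B+\bbeta_X)+(1-u)K_X+\omega$$
has a good minimal model or a Mori fiber space. If $\xi$ is nef, then it is semi-ample.
\end{thm}
\begin{proof}
Take $t>u$ close to $u$, and use the pair $(X,tB+t\bbeta)$. Then $\xi=D_u+\big(\omega-(t-u)(B+\bbeta_X)\big)$ is admissible, and Theorem \ref{thm: adm} applies.
\end{proof}

\subsection{Final remarks}

\begin{rem}
The condition $qt<1$ is used twice, in \eqref{eq: ode} and at the end of the proof of Proposition \ref{prop: psef}. For $q=1$, the coefficient of $L_X$ cannot be pushed beyond $1$. Indeed, let $X$ be a product of two curves of genus at least two, and let $\Ff$ be given by one projection. Then $K_X-tL_X$ is not nef for $t>1$, although $X$ contains no rational curve.
\end{rem}

\begin{rem}
For $q\geq2$, we expect Theorem \ref{thm: higher} to hold for all $u\leq1$. One could try to repeat Step 2 of the proof of Theorem \ref{thm: key} with $D_u$ in place of $D$, and to increase $u$ gradually. Among other things, this requires arbitrarily high models on which the adjoint structure is lc. We have not constructed such models.
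\end{rem}

\end{document}
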